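\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\bZ{\mathbf Z}
\def\bQ{\mathbf Q}
\def\bC{\mathbf C}
\def\bP{\mathbf P}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cI{\mathcal I}
\def\cM{\mathcal M}
\def\cO{\mathcal O}
\def\cQ{\mathcal Q}
\def\cT{\mathcal T}
\def\cZ{\mathcal Z}
\def\KKK{\mathrm{K3}^{[2]}}
\def\sEnd{\mathcal E\!\mathit{nd}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\CH}{CH}
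\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Integral Hodge classes on hyperk\"ahler fourfolds]
{Integral Hodge classes on hyperk\"ahler fourfolds of $\KKK$-type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a projective hyperk\"ahler fourfold of $\KKK$-type whose
transcendental Hodge structure has endomorphism field $\bQ$ or an imaginary
quadratic field. We prove that $X$ satisfies the integral Hodge conjecture in
all degrees. This covers the very general member of every polarized family and
of every Noether--Lefschetz locus, in particular for Debarre--Voisin fourfolds.
The cycles come from projective bundles on Hilbert squares which deform over a
whole moduli space of polarized fourfolds. As an application, the Peskine
sixfolds lying on infinitely many Heegner divisors admit an integral
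cohomological decomposition of the diagonal.
\end{abstract}

\subjclass{14C30, 14C25, 14J42, 14J45}
\keywords{Hyperk\"ahler fourfolds, integral Hodge conjecture, Peskine varieties}

\maketitle
\tableofcontents

\section{Introduction}

Fano varieties of K3 type share a Hodge structure with a hyperk\"ahler
manifold, and questions about their cycles can often be answered on the
hyperk\"ahler side. A general trivector $\sigma\in\bigwedge^3V_{10}^\vee$
provides a good example. It defines the Debarre--Voisin fourfold
$X_6^\sigma\subset\Gr(6,V_{10})$, which is hyperk\"ahler of $\KKK$-type
\cite{DV}, and two Fano varieties: the Peskine sixfold
$X_1^\sigma\subset\bP(V_{10})$ and a hyperplane section $X_3^\sigma$ of
$\Gr(3,V_{10})$. Benedetti and Song \cite{BS} identified the three integral
Hodge structures. They deduced the integral Hodge conjecture for $X_1^\sigma$
and $X_3^\sigma$ from the theorem of Mongardi and Ottem \cite{MO} on curve
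classes of hyperk\"ahler manifolds.

This leaves open the conjecture for $X_6^\sigma$ itself, where one must
construct surfaces. The same question arises for any projective fourfold $X$ of
$\KKK$-type. The products of classes of degree two generate a subgroup of index
$5\cdot2^{23}$ in $H^4(X,\bZ)$, and divisors and Chern classes never generate
all the integral Hodge classes. Moreover, most polarized families have no known
projective model in which to look for surfaces. To our knowledge, the positive
results so far concern specific models: varieties of lines of very general
cubic fourfolds (see \cite{She}) and Hilbert squares of K3 surfaces (see
\cite{Nov}). In this paper we treat all polarizations and all Picard lattices
at once.
\medskip

\noindent{\bf The integral Hodge conjecture.}
Let $T(X)\subset H^2(X,\bQ)$ be the transcendental Hodge structure. Its
endomorphism algebra $\End_{\Hdg}(T(X))$ is a totally real field or a CM field
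\cite{Zar}.

\begin{theorem}[see Theorem~\ref{thm:IHC}]\label{thm:A}
Let $X$ be a projective hyperk\"ahler fourfold of $\KKK$-type such that
$\End_{\Hdg}(T(X))$ is $\bQ$ or an imaginary quadratic field. Then every
integral Hodge class on $X$ is algebraic.
\end{theorem}

The hypothesis holds for a very general fourfold with any prescribed Picard
lattice. It holds for \emph{every} fourfold of Picard number
$4,6,10,12,16,18,20$ or $21$. In each $20$-dimensional moduli space of
polarized fourfolds, it fails only on a countable union of subvarieties of
dimension at most $9$ (Remark~\ref{rem:hyp}).

Theorem~\ref{thm:A} follows from a statement which needs no hypothesis on
$T(X)$.

\begin{theorem}[see Proposition~\ref{prop:polarized} and
Theorem~\ref{thm:algebraic}]\label{thm:B}
Let $X$ be a projective hyperk\"ahler fourfold of $\KKK$-type. Every class in
$H^4(X,\bZ)$ which is a rational linear combination of $c_2(X)$ and of products
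of divisor classes is algebraic. In particular $\frac13c_2(X)$ is algebraic,
and so is $\frac1{24}\big(3h^2+c_2(X)\big)$ for each polarization $h$ of
divisibility $2$.
\end{theorem}

Let us explain where the cycles come from. We start with a K3 surface $(S,L)$
of genus $g$ and a general set $W\subset S$ of $g-1-k$ points. The sheaf
$L\otimes\cI_W$ gives a vector bundle $V$ of rank $k$ on $S^{[2]}$. By a
theorem of Addington \cite{Add}, the space containing the obstruction to
deforming $\bP(V)$ along with $S^{[2]}$ has dimension one. It follows that
$\bP(V)$ deforms over a hypersurface in the deformation space of $S^{[2]}$. A
computation of Chern classes shows that this hypersurface is the Hodge locus of
a class $h$. Table~\ref{table} lists choices of $k$ and $g$ which produce every
type of polarization. There $\ell$ is the class induced by $L$, and $2\delta_0$
is the class of the divisor of non-reduced subschemes.

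\begin{table}[ht]
\centering
\def\arraystretch{1.4}
\begin{tabular}{|r|c|c|}
\hline
divisibility of $h$ & $1$ & $2$\\
square of $h$ (with $d\ge1$) & $2d$ & $8d-2$\\
\hline
rank $k$ of $V$ & $10$ & $11$\\
genus $g$ of $S$ & $d+37$ & $d+43$\\
the class $h$ on $S^{[2]}$ & $\ell-6\delta_0$ & $2\ell-13\delta_0$\\
\hline
class shown to be algebraic & $\frac13c_2$ & $\frac1{24}(3h^2+c_2)$\\
\hline
\end{tabular}
\medskip
\caption{The bundles used for each type of polarization}\label{table}
\end{table}

Bundles obtained from Addington's functor were studied on Hilbert schemes by
Reede and Zhang \cite{RZ}. The idea of obtaining cycles on general
hyperk\"ahler manifolds by deforming sheaves or projective bundles goes back to
Markman \cite{Mar2}; see also the modular bundles of O'Grady \cite{OG2}. The
discriminant of their sheaves remains a Hodge class on all deformations. Ours
does so only along a hypersurface, and this lets us choose the rank
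independently of the degree of the polarization.
\medskip

\noindent{\bf The diagonal of the Peskine variety.}
Let $Y$ be a smooth projective variety and let $y\in Y$. Following Voisin
\cite{Voi}, we say that $n\Delta_Y$ \emph{decomposes cohomologically} if
$n\big([\Delta_Y]-[Y\times y]\big)\in H^*(Y\times Y,\bZ)$ is the class of a
cycle supported on $D\times Y$, for some closed subset $D\subsetneq Y$. For
$n=1$, this is a necessary condition for stable rationality. As in \cite{BS},
let $\cD_{2e}$ denote the Heegner divisor of discriminant $2e$ in the period
space of Debarre--Voisin fourfolds.

\begin{theorem}[see Theorem~\ref{thm:diagonal}]\label{thm:C}
Let $Y=X_1^\sigma$ be a smooth Peskine sixfold. Then $2\Delta_Y$ decomposes
cohomologically. If the period of $X_6^\sigma$ lies on $\cD_{2e}$ with $e$ odd,
then $\Delta_Y$ decomposes cohomologically.
\end{theorem}

The condition on the discriminant is the same as in Voisin's theorem on special
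cubic fourfolds \cite{Voi}, and the use of surfaces with an odd intersection
number is inspired by her work and by \cite{She}. Rationality of smooth Peskine
sixfolds has been studied inside the divisor $\cD_{24}$; see \cite{BF,Ohm}.

Two questions are not settled here. For the remaining endomorphism fields,
Theorem~\ref{thm:B} says nothing about the extra Hodge classes; in the totally
real case their algebraicity is open in general even with rational
coefficients. Secondly, Theorem~\ref{thm:C} is a statement in cohomology. We do
not prove a decomposition in the Chow group, nor decide whether the very
general Peskine sixfold is stably rational.
\medskip

The paper is organized as follows. Section~\ref{sec:general} gives generators
for the group of classes appearing in Theorem~\ref{thm:B}. The bundles are
constructed and deformed in Section~\ref{sec:bundles}. Theorems~\ref{thm:A}
and~\ref{thm:B} are proved in Section~\ref{sec:IHC}, and Theorem~\ref{thm:C} in
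Section~\ref{sec:Peskine}. The Appendix contains a Brill--Noether estimate.
\medskip

\noindent{\bf Notation.} \emph{Cycles.} We work over $\bC$. An integral
cohomology class is \emph{algebraic} if it is a $\bZ$-linear combination of
classes of subvarieties. The projective bundle $\bP(V)$ parametrizes lines in
the fibers of $V$.

\smallskip\noindent\emph{Lattices.} For $X$ of $\KKK$-type, we put
$\Lambda=H^2(X,\bZ)$ and we denote by $q$ the Beauville--Bogomolov--Fujiki
form, with $q(a)=q(a,a)$. The \emph{divisibility} of a non-zero class $a$ is
the positive generator of $q(a,\Lambda)$. A polarization is a primitive ample
class. For a prime $p$ and an abelian group $M$, we write
$M_{(p)}=M\otimes\bZ_{(p)}$.

\section{General results for fourfolds of
\texorpdfstring{$\KKK$}{K3[2]}-type}\label{sec:general}

In this section we reduce the problem to the algebraicity of two kinds of
classes. The integral structure of $H^4$ is known, and the case of Picard
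number one of Proposition~\ref{prop:generators} is due to Shen \cite{She}.

\subsection{Integral cohomology in degree four}

We use the following standard facts (see \cite{OG1,BNS}). The group
$H^*(X,\bZ)$ is torsion-free and vanishes in odd degrees. Cup product
identifies $\Sym^2\Lambda_\bQ$ with $H^4(X,\bQ)$, and
\begin{equation}\label{eq:fujiki}
\int_Xa_1a_2a_3a_4=q(a_1,a_2)q(a_3,a_4)+q(a_1,a_3)q(a_2,a_4)
+q(a_1,a_4)q(a_2,a_3).
\end{equation}
Let $q^\vee=\sum q^{ij}e_ie_j$, where $(q^{ij})$ is the inverse of the Gram
matrix of a basis $(e_i)$ of $\Lambda$. Then $c_2(X)=\frac65q^\vee$. We put
\[
c=\tfrac13c_2(X)=\tfrac25q^\vee,\qquad\text{so that}\quad
\int_Xc\,a_1a_2=10\,q(a_1,a_2).
\]

Fix an orthogonal decomposition $\Lambda=\Lambda_0\oplus\bZ\delta_0$, obtained
by parallel transport from a Hilbert square. Here $\Lambda_0$ is the K3 lattice
and $q(\delta_0)=-2$. The set
\[
\cE=\delta_0+2\Lambda
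=\{\delta\in\Lambda\smallsetminus2\Lambda\mid q(\delta,\Lambda)\subset2\bZ\}
\]
does not depend on this choice. Its primitive elements are the primitive
classes of divisibility $2$, and their squares are congruent to $-2$ modulo
$8$. For $\delta\in\cE$ we define
\[
\gamma_\delta=\tfrac18(\delta^2+c).
\]
For all $a\in\Lambda$, we have
\begin{equation}\label{eq:difference}
\gamma_{\delta+2a}-\gamma_\delta=\tfrac12a(a+\delta).
\end{equation}
Write $q^\vee=2\theta-\frac12\delta_0^2$. Since $\Lambda_0$ is even and
unimodular, $\theta$ belongs to $\Sym^2\Lambda_0$, and
\begin{equation}\label{eq:theta}
5c=4\theta-\delta_0^2,\qquad10\gamma_{\delta_0}=\theta+\delta_0^2.
\end{equation}

\begin{lemma}\label{lem:H4}
The classes $c$ and $\gamma_\delta$ are integral. The group $H^4(X,\bZ)$ is
generated by $\Sym^2\Lambda$ and the classes $\gamma_\delta$, for
$\delta\in\cE$. On a Hilbert square $S^{[2]}$, the class $\gamma_{\delta_0}$ is
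that of the surface $S_x$ of subschemes whose support contains a given point
$x\in S$.
\end{lemma}

\begin{proof}
We may assume that $X=S^{[2]}$. The surface $S_x$ is the blow-up of $S$ at $x$.
Classes in $\Lambda_0=H^2(S,\bZ)$ restrict to their pull-backs, and $\delta_0$
restricts to the exceptional curve. By \eqref{eq:fujiki}, the classes $[S_x]$
and $\gamma_{\delta_0}$ have the same intersection numbers with
$\Sym^2\Lambda$, so they are equal. The classes $\frac12a(a+\delta_0)$ are
integral by \cite{QW} (see also \cite{She}). Hence all the $\gamma_\delta$ are
integral by \eqref{eq:difference}, and so is $c$.

Let $a_1,\dots,a_{22}$ be a basis of $\Lambda_0$. The $23$ elements
$\theta+\delta_0^2$ and $a_i(a_i+\delta_0)$ of $\Sym^2\Lambda$ are linearly
independent modulo $2$, and the first is not divisible by $5$. Therefore the
$\gamma_\delta$ generate a subgroup of $H^4(X,\bZ)/\Sym^2\Lambda$ of order at
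least $5\cdot2^{23}$. This is the order of the whole quotient \cite{BNS}.
\end{proof}

\subsection{Generators}

Assume now that $X$ is projective and put $N=\NS(X)$. This is a saturated
sublattice of $\Lambda$ of rank at most $21$. The group in Theorem~\ref{thm:B}
is
\[
A(X)=H^4(X,\bZ)\cap\big(\Sym^2N_\bQ+\bQ c\big).
\]

\begin{proposition}\label{prop:generators}
The group $A(X)$ is generated by $\Sym^2N$, the class $c$, and the classes
$\gamma_\delta$ for $\delta\in N\cap\cE$.
\end{proposition}

\begin{proof}
Let $B\subset A(X)$ be the subgroup generated by these classes. We show that
each $x\in A(X)_{(p)}$ lies in $B_{(p)}$, for every prime $p$. Since $N$ is
saturated, we have
\begin{equation}\label{eq:saturated}
\Sym^2N_\bQ\cap\Sym^2\Lambda_{(p)}=\Sym^2N_{(p)}.
\end{equation}

We view an element $P$ of $\Sym^2\Lambda_\bQ$ as a quadratic polynomial on
$\Lambda^\vee$, and we use $q$ to identify $\Lambda^\vee$ with
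$\Lambda_0\oplus\frac12\bZ\delta_0$. For $f\in\Lambda^\vee$, let $\partial_f$
be the derivative defined by $\partial_f(ab)=f(a)b+f(b)a$. If
$P\in\Sym^2\Lambda_{(p)}$, then $P(f)\in\bZ_{(p)}$ and
$\partial_fP\in\Lambda_{(p)}$. The element $Q=5c=2q^\vee$ lies in
$\Sym^2\Lambda$ and satisfies
\[
Q(f)=2q(f),\qquad\partial_fQ=4f.
\]
Let $N^\circ\subset\Lambda^\vee$ be the annihilator of $N$. It is saturated of
rank at least $2$. For $f\in N^\circ$ and $y\in\Sym^2N_\bQ$, both $y(f)$ and
$\partial_fy$ vanish.

Suppose first that $p$ is odd. By Lemma~\ref{lem:H4}, after subtracting an
element of $\bZ_{(p)}c$ we may assume that $x\in\Sym^2\Lambda_{(p)}$. Write
$x=y+tQ$ with $y\in\Sym^2N_\bQ$ and $t\in\bQ$. For a primitive $f\in N^\circ$,
we get $4tf\in\Lambda_{(p)}=\Lambda^\vee_{(p)}$. Hence $t\in\bZ_{(p)}$, and we
conclude by \eqref{eq:saturated}.

Suppose now that $p=2$. Put $P=2x$ and fix $\delta\in\cE$. By
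Lemma~\ref{lem:H4}, \eqref{eq:difference} and \eqref{eq:theta}, the element $P$
lies in $\Sym^2\Lambda_{(2)}$ and
\[
P\equiv a(a+\delta)+\varepsilon(\theta+\delta_0^2)\pmod2
\]
for some $a\in\Lambda$ and $\varepsilon\in\{0,1\}$. If $f_0$ denotes the
component of $f\in\Lambda^\vee$ in $\Lambda_0$, then
\[
\partial_fP\equiv f(a)\delta+f(\delta)a+\varepsilon f_0\pmod{2\Lambda_{(2)}}.
\]
We claim that if $\partial_fP\in2\Lambda_{(2)}$ for all $f\in N^\circ$, then
\begin{equation}\label{eq:claim}
\varepsilon=0\quad\text{and}\quad
f(a)\delta+f(\delta)a\in2\Lambda\quad\text{for all }f\in N^\circ.
\end{equation}
Indeed, as $N^\circ$ has rank at least $2$, it contains a primitive element $f$
with $f(\delta)$ even. Then $f(\delta_0)$ is even, so $f_0\notin2\Lambda_0$.
Thus $\delta$ and $f_0$ are independent modulo $2$, which forces
$\varepsilon=0$. The claim follows. We now distinguish two cases.

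\smallskip\noindent{\bf Case 1.} \emph{The set $N\cap\cE$ is empty.} Then
$\delta_0\notin N+2\Lambda$, so there exists $f_1\in N^\circ$ with
$f_1(\delta_0)$ odd. The integer $Q(f_1)=2q(f_1)$ is odd. Write $P=y+tQ$ as
above. Evaluating at $f_1$ gives $t\in\bZ_{(2)}$. Hence
$\partial_fP=4tf\in2\Lambda_{(2)}$ for all $f\in N^\circ$, and \eqref{eq:claim}
holds. Taking $f=f_1$, we find that $a$ is congruent to $0$ or $\delta$ modulo
$2$. Therefore $P\equiv0\pmod2$, that is, $x\in\Sym^2\Lambda_{(2)}$. Evaluating
$x$ at $f_1$ now gives $t/2\in\bZ_{(2)}$, and we conclude by
\eqref{eq:saturated}.

\smallskip\noindent{\bf Case 2.} \emph{The set $N\cap\cE$ is not empty.} We
choose $\delta$ in this set and write $x=y+s\gamma_\delta$ with
$y\in\Sym^2N_\bQ$ and $s\in\bQ$. For a primitive $f\in N^\circ$, we have
$\partial_fP=sf/5\in\Lambda^\vee_{(2)}$, so $s\in\bZ_{(2)}$. Subtracting
$s\gamma_\delta$, we may assume that $x\in\Sym^2N_\bQ$. Then $\partial_fP=0$
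for all $f\in N^\circ$, and \eqref{eq:claim} says that $\varepsilon=0$ and that
$f(a)$ is even for all such $f$. Thus $a\in N+2\Lambda$, and we may take
$a\in N$. By \eqref{eq:saturated}, the class $x-\frac12a(a+\delta)$ lies in
$\Sym^2N_{(2)}$. By \eqref{eq:difference}, the class $\frac12a(a+\delta)$ lies
in $B$.
\end{proof}

\section{Projective bundles on Hilbert squares and their deformations}
\label{sec:bundles}

Throughout this section, we fix integers $k\ge10$ and $g\ge k+2$, and we put
$m=g-1-k$. Let $S$ be a K3 surface with $\Pic(S)=\bZ L$, where $L$ is ample and
$L^2=2g-2$. Let $X=S^{[2]}$, and let $\ell\in\Lambda_0$ be the class of $L$.

\subsection{Construction of a vector bundle}

Let $\cZ\subset S\times X$ be the universal subscheme, and consider the functor
\[
\Phi\colon D^b(S)\longrightarrow D^b(X),\qquad
\Phi(F)=R\pr_{X*}\big(\cI_\cZ\otimes^L\pr_S^*F\big).
\]
We will use the following result from \cite{Add}.

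\begin{theorem}[Addington]\label{thm:Addington}
If $\Psi$ is the right adjoint of $\Phi$, then
$\Psi\circ\Phi\simeq\mathrm{id}\oplus[-2]$. In particular, for all
$F\in D^b(S)$,
\[
\Ext^i_X\big(\Phi(F),\Phi(F)\big)\simeq\Ext^i_S(F,F)\oplus\Ext^{i-2}_S(F,F).
\]
\end{theorem}

Let $W\subset S$ be a general set of $m$ points. We put $F=L\otimes\cI_W$ and
$V=\Phi(F)$. Note that $\ch(F)=(1,\ell,k)$ and $\chi(F)=k+2$. We write
$\sEnd_0$ for traceless endomorphisms.

\begin{lemma}\label{lem:bundle}
The object $V$ is a vector bundle of rank $k$, and $H^2(X,\sEnd_0V)$ has
dimension one.
\end{lemma}

\begin{proof}
As $\cI_\cZ$ is flat over $X$, the derived fiber of $V$ at a point $[Z]$ is
$R\Gamma(S,L\otimes\cI_W\otimes^L\cI_Z)$. For $i\ge1$ we have
\[
\mathcal T\!\mathit{or}_i(\cI_W,\cI_Z)\simeq
\mathcal T\!\mathit{or}_{i+2}(\cO_W,\cO_Z)=0,
\]
since $S$ is a smooth surface. The surjection
$\cI_W\otimes\cI_Z\to\cI_W\cI_Z$ has a kernel of finite length, so
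\[
H^i(S,L\otimes\cI_W\otimes\cI_Z)=H^i(S,L\otimes\cI_W\cI_Z)
\quad\text{for }i\ge1.
\]
The ideal $\cI_W$ is locally generated by two elements, hence
$\cI_W/\cI_W\cI_Z=\cI_W\otimes\cO_Z$ has length at most $4$. Thus $\cI_W\cI_Z$
defines a subscheme of length at most $m+4$ containing $W$. The group above
vanishes for $i=1$ by Lemma~\ref{lem:generalW}, and for $i=2$ because
$H^2(S,L)=0$. All derived fibers of $V$ are therefore concentrated in degree
$0$. So $V$ is a vector bundle, of rank $\chi(F)-2=k$.

The sheaf $F$ is torsion-free of rank one, so $\Hom(F,F)$ and its Serre dual
$\Ext^2(F,F)$ have dimension one. Theorem~\ref{thm:Addington} gives
$h^2(X,\sEnd V)=2$. We conclude using $\sEnd V=\cO_X\oplus\sEnd_0V$ and
$h^2(X,\cO_X)=1$.
\end{proof}

\begin{lemma}\label{lem:discriminant}
The discriminant $\Delta(V)=c_1(V)^2-2k\ch_2(V)$ is given by
\[
\Delta(V)=\tfrac14\big(\lambda^2+k^2c\big),\qquad\text{where}\quad
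\lambda=2\ell-(k+2)\delta_0.
\]
\end{lemma}

\begin{proof}
Let $p\colon\cZ\to S$ and $\rho\colon\cZ\to X$ be the projections. The map
$\rho$ is a double cover between smooth varieties. We have
$\rho_*\cO_\cZ=\cO_X\oplus\cO_X(-\delta_0)$, and the relative canonical class
is $\rho^*\delta_0$. Moreover $\rho_*p^*[L]=\ell$, and
$\rho_*p^*[x]=[S_x]=\gamma_{\delta_0}$ by Lemma~\ref{lem:H4}. By
Grothendieck--Riemann--Roch,
\[
\ch(\rho_*Lp^*F)=2+(\ell-\delta_0)
+\big(\tfrac12\delta_0^2-\tfrac12\ell\delta_0+k\gamma_{\delta_0}\big)+\cdots.
\]
In K-theory, $[V]=\chi(F)[\cO_X]-[\rho_*Lp^*F]$. Hence
\begin{align*}
\Delta(V)&=(\ell-\delta_0)^2+k(\delta_0^2-\ell\delta_0)
+\tfrac{k^2}4(\delta_0^2+c)\\
&=\big(\ell-\tfrac{k+2}2\delta_0\big)^2+\tfrac{k^2}4c.\qedhere
\end{align*}
\end{proof}

\subsection{Deformations}

Let $\pi\colon P=\bP(V)\to X$ be the projection. Let $\Def(X)$ be the base of
the Kuranishi family of $X$, over which we identify the cohomology groups of
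the fibers by parallel transport. The locus $\Def(X,\lambda)$ where $\lambda$
remains of type $(1,1)$ is a smooth hypersurface. Its tangent space is
\[
H^1(X,\cT_X)_\lambda=\{\eta\in H^1(X,\cT_X)\mid
\eta\lrcorner\lambda=0\text{ in }H^2(X,\cO_X)\}.
\]

\begin{lemma}\label{lem:unobstructed}
We have $H^2(P,\cT_P)=0$, and the image of the natural map
$H^1(P,\cT_P)\to H^1(X,\cT_X)$ is $H^1(X,\cT_X)_\lambda$.
\end{lemma}

\begin{proof}
The terms of the sequence $0\to\cT_{P/X}\to\cT_P\to\pi^*\cT_X\to0$ have no
higher direct images. Its direct image
\[
0\longrightarrow\sEnd_0V\longrightarrow\pi_*\cT_P\longrightarrow\cT_X
\longrightarrow0
\]
is the Atiyah sequence of $V$ modulo scalars. Up to sign, its extension class
is the traceless part $\alpha\in H^1(X,\sEnd_0V\otimes\Omega_X^1)$ of the
Atiyah class. Since $H^2(X,\cT_X)\simeq H^{1,2}(X)=0$, we obtain an exact
sequence
\[
H^1(P,\cT_P)\longrightarrow H^1(X,\cT_X)\stackrel{o}{\longrightarrow}
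H^2(X,\sEnd_0V)\longrightarrow H^2(P,\cT_P)\longrightarrow0,
\]
with $o(\eta)=\pm\,\eta\lrcorner\alpha$.

In $H^2(X,\Omega_X^2)$, the class $\Delta(V)$ is a non-zero constant times
$\tr(\alpha^2)$. Contraction with $\eta$ is a derivation, so $o(\eta)=0$
implies $\eta\lrcorner\Delta(V)=0$. On the other hand $\eta\lrcorner c=0$ for
every $\eta$, because $c_2$ is a Hodge class on all deformations of $X$. By
Lemma~\ref{lem:discriminant},
\[
\eta\lrcorner\Delta(V)=\tfrac12\lambda\cdot(\eta\lrcorner\lambda).
\]
Since $H^4(X,\bC)=\Sym^2H^2(X,\bC)$ and $\lambda\neq0$, this product vanishes
only if $\eta\lrcorner\lambda=0$. Thus $\ker(o)$ is contained in the hyperplane
$H^1(X,\cT_X)_\lambda$. The target of $o$ has dimension one by
Lemma~\ref{lem:bundle}. So $o$ is surjective and its kernel is that hyperplane.
\end{proof}

\begin{proposition}\label{prop:deform}
Assume that $q(\lambda)>0$. For all $t$ in a neighborhood of the origin in
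$\Def(X,\lambda)$, the fourfold $X_t$ is projective and the class
\[
\tfrac18k^k\big(\lambda^2+k^2c\big)\in H^4(X_t,\bZ)
\]
is algebraic.
\end{proposition}

\begin{proof}
We first compute on $X$. Let $\zeta=c_1(\cO_P(1))$. As $c_1(X)=0$, we have
$c_1(P)=k\zeta+\pi^*c_1(V)$. This is $k$ times the tautological class of the
formal twist $V'=V\otimes(\det V)^{-1/k}$. Since $c_1(V')=0$, the second Segre
class of $V'$ is $-c_2(V')=-\Delta(V)/2k$. Hence
\begin{equation}\label{eq:segre}
\pi_*\big(c_1(P)^{k+1}\big)=-\tfrac12k^k\Delta(V)
=-\tfrac18k^k\big(\lambda^2+k^2c\big).
\end{equation}

By Lemma~\ref{lem:unobstructed}, the base $K$ of the Kuranishi family of $P$ is
smooth. The pull-back maps $H^i(X,\cT_X)\to H^i(P,\pi^*\cT_X)$ are
isomorphisms. Under this condition, the stability theorem of Kodaira and
Horikawa \cite{Kod,Hor} states that, after shrinking $K$, the map $\pi$ extends
to a family of holomorphic maps $\pi_s\colon P_s\to X_s$, for $s\in K$, where
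$(X_s)$ is a deformation of $X$. The maps $\pi_s$ are smooth, and their fibers
are isomorphic to $\bP^{k-1}$ by rigidity. Let $\psi\colon K\to\Def(X)$ be the
classifying map. Its differential at the origin is the map of
Lemma~\ref{lem:unobstructed}.

Formula \eqref{eq:segre} is topological, so it holds for every $\pi_s$. It
shows that $\lambda^2$ has type $(2,2)$ on $X_s$. The component of type $(4,0)$
of $\lambda^2$ is $(\lambda^{2,0})^2$, so $\lambda^{2,0}=0$. As $\lambda$ is
real, it has type $(1,1)$ on $X_s$. Thus $\psi$ maps $K$ to $\Def(X,\lambda)$.
By Lemma~\ref{lem:unobstructed} this map is a submersion at the origin, and its
image contains a neighborhood of the origin.

Since $q(\lambda)>0$, each $X_s$ is projective by Huybrechts' criterion
\cite{Huy}. The anticanonical bundle of $P_s$ is $\pi_s$-ample, so $P_s$ is
projective too. The left-hand side of \eqref{eq:segre} for $\pi_s$ is therefore
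the class of an algebraic cycle with integer coefficients.
\end{proof}

\section{The integral Hodge conjecture}\label{sec:IHC}

\subsection{Polarized fourfolds}

Let $\cM$ be the moduli space of polarized fourfolds $(X,h)$ of $\KKK$-type,
with fixed square and divisibility. When it is not empty, it is irreducible of
dimension $20$ (see \cite{GHS,Apo,DM}). We recall a standard specialization
argument.

\begin{lemma}\label{lem:spread}
Let $r,s\in\bQ$. If the class $rh^2+sc$ is integral and algebraic for all
$(X,h)$ in a non-empty analytically open subset of $\cM$, then it is algebraic
for all $(X,h)$ in $\cM$.
\end{lemma}

\begin{proof}
The space $\cM$ is the quotient, by a connected group, of a smooth open subset
$U$ of a Hilbert scheme. So $U$ is irreducible, and it carries a smooth
projective family containing every member of $\cM$. The relative Hilbert scheme
of this family has countably many components, each proper over $U$, and
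integral cycle classes are locally constant in flat families. Hence the set of
points of $U$ where $rh^2+sc$ is a difference of classes of effective cycles is
a countable union of Zariski closed subsets. It contains a non-empty open set,
so it is all of $U$ by Baire's theorem.
\end{proof}

\begin{proposition}\label{prop:polarized}
Let $(X,h)$ be a polarized fourfold of $\KKK$-type. Then $c$ is algebraic. If
$h$ has divisibility $2$, then $\gamma_h$ is algebraic.
\end{proposition}

\begin{proof}
Either $h$ has divisibility $1$ and square $2d$, or it has divisibility $2$ and
square $8d-2$, for some $d\ge1$. We apply Section~\ref{sec:bundles} with the
values of $k$ and $g$ given in Table~\ref{table}.
\begin{itemize}
\item In the first case, $k=10$ and $g=d+37$. Then $\lambda=2h_0$, where
$h_0=\ell-6\delta_0$ is primitive of divisibility $1$, and
$q(h_0)=2g-2-72=2d$.
\item In the second case, $k=11$ and $g=d+43$. Then $\lambda=h_0$, where
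$h_0=2\ell-13\delta_0$ is primitive of divisibility $2$, and
$q(h_0)=8(g-1)-338=8d-2$.
\end{itemize}
At a very general point of $\Def(S^{[2]},\lambda)$, the fourfold is projective
with Picard group $\bZ h_0$, so one of $\pm h_0$ is ample. The same is true at
nearby points, and these give an open subset of the moduli space $\cM$
containing $(X,h)$. We can therefore apply Proposition~\ref{prop:deform} and
Lemma~\ref{lem:spread}.

In the first case, we find that $5\cdot10^9(h^2+25c)$ is algebraic on $X$. Thus
$125\cdot10^9c$ is algebraic. Since $3c=c_2(X)$ is algebraic, so is $c$.

In the second case, we find that
\[
\tfrac18\,11^{11}(h^2+121c)=11^{11}\big(\gamma_h+5c_2(X)\big)
\]
is algebraic on $X$. Thus $11^{11}\gamma_h$ is algebraic. Since
$24\gamma_h=3h^2+c_2(X)$ is algebraic, so is $\gamma_h$, and so is
$c=8\gamma_h-h^2$.
\end{proof}

\subsection{Arbitrary Picard lattices}

\begin{theorem}\label{thm:algebraic}
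For every projective fourfold $X$ of $\KKK$-type, all classes in $A(X)$ are
algebraic.
\end{theorem}

\begin{proof}
The class $c$ is algebraic by Proposition~\ref{prop:polarized}. In view of
Proposition~\ref{prop:generators}, it remains to treat $\gamma_\delta$ for
$\delta\in N\cap\cE$. Choose $b\in N$ such that $\delta+4b$ is ample, and write
$\delta+4b=jh$ for a polarization $h$. Since $\delta+4b\in\cE$, the integer $j$
is odd and $h$ has divisibility $2$. Now
\[
\gamma_\delta=\gamma_h+\tfrac{j^2-1}8\,h^2-\delta b-2b^2,
\]
and $8$ divides $j^2-1$. We conclude by Proposition~\ref{prop:polarized}.
\end{proof}

\begin{theorem}\label{thm:IHC}
Let $X$ be a projective fourfold of $\KKK$-type such that $\End_{\Hdg}(T(X))$
is $\bQ$ or an imaginary quadratic field. Then the integral Hodge conjecture
holds for $X$ in all degrees.
\end{theorem}

\begin{proof}
Degrees $0$ and $8$ are clear, degree $2$ is the Lefschetz theorem on
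$(1,1)$-classes, and degree $6$ is \cite[Theorem~0.1]{MO}. In degree $4$, write
$T=T(X)$ and
\[
H^4(X,\bQ)=\Sym^2N_\bQ\oplus(N_\bQ\otimes T)\oplus\Sym^2T.
\]
The middle summand contains no non-zero Hodge class. The form $q$ identifies
the Hodge classes in $\Sym^2T$ with the self-adjoint elements of
$\End_{\Hdg}(T)$. These form the maximal totally real subfield \cite{Zar},
which is $\bQ$ by assumption. The identity corresponds to the component of
$q^\vee$ in $\Sym^2T$, which is congruent to $q^\vee$ modulo $\Sym^2N_\bQ$.
Hence $A(X)$ is the group of all integral Hodge classes of degree $4$, and
Theorem~\ref{thm:algebraic} applies.
\end{proof}

\begin{remark}\label{rem:hyp}
Suppose that the hypothesis fails, so that the maximal totally real subfield of
$\End_{\Hdg}(T)$ has degree $n\ge2$. Write $\dim T=nr$. The line $H^{2,0}(X)$
and its conjugate lie in the same eigenspace for this subfield, which has
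dimension $r$. Thus $2\le r\le11$. It follows that the period lies in one of
countably many quadrics of dimension $r-2\le9$. It also follows that
$\dim T=23-\operatorname{rank}N$ is not prime, which gives the list of Picard
numbers in the introduction.
\end{remark}

\begin{remark}
Let $X_6^\sigma$ be a Debarre--Voisin fourfold, with Pl\"ucker polarization $H$
and tautological quotient bundle $\cQ$. The normal sequence gives
$c_2(X_6^\sigma)=8c_2(\cQ)-3H^2$, so that $\gamma_H=\frac13c_2(\cQ)$. For very
general $\sigma$, the Schubert classes therefore span a subgroup of index $3$
in the group $\bZ H^2\oplus\bZ\gamma_H$ of integral Hodge classes. A similar
index $3$ was observed in \cite{BS} on $X_1^\sigma$ and $X_3^\sigma$.
\end{remark}

\section{Heegner divisors and the diagonal of the Peskine variety}
\label{sec:Peskine}

In this section, $\sigma$ is a trivector such that $Y=X_1^\sigma$ is smooth of
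dimension $6$. Then $X=X_6^\sigma$ is a smooth fourfold \cite{BS}. Its
polarization $H$ has square $22$ and divisibility $2$. We denote by $h$ the
hyperplane class of $Y$.

\subsection{The incidence correspondence}

Let $I\in\CH^3(Y\times X)$ be the class of the incidence variety, and let
$I_*\colon H^{2j}(Y,\bQ)\to H^{2j-6}(X,\bQ)$ be the induced maps. We use the
following results. The first is from \cite{BFM} and the other two are from
\cite{BS}.
\begin{enumerate}
\item The group $H^*(Y,\bZ)$ is torsion-free and vanishes in odd degrees. The
even Betti numbers are $1,1,24,24,24,1,1$.
\item The integral Hodge conjecture holds for $Y$ in all degrees.
\item The map $\alpha\mapsto I_*(h\alpha)$ is a Hodge isometry from
$H^6(Y,\bZ)_{\mathrm{van}}$, which is the orthogonal of two algebraic classes,
onto $\big(H^2(X,\bZ)_{\mathrm{prim}},-q\big)$.
\end{enumerate}
Write $H^*(Y,\bQ)=\Hdg(Y)_\bQ\oplus T^*$, where $\Hdg(Y)$ is the group of
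integral Hodge classes and $T^*$ is its orthogonal for the Poincar\'e pairing.
By (1) and the hard Lefschetz theorem, $T^*=T^4\oplus T^6\oplus T^8$, with
$T^6=hT^4$ and $T^8=h^2T^4$. By (3), the map $\varphi(\alpha)=I_*(h^2\alpha)$
sends $T^4$ to $T(X)$ and satisfies
\begin{equation}\label{eq:isometry}
q\big(\varphi(\alpha),\varphi(\beta)\big)=-\int_Yh^2\alpha\beta
\qquad\text{for }\alpha,\beta\in T^4.
\end{equation}

By \eqref{eq:fujiki} and Proposition~\ref{prop:generators}, for each
$x\in A(X)$ there is an integer $\mu(x)$ such that
\[
\int_Xx\,uv=\mu(x)\,q(u,v)\qquad\text{for all }u,v\in T(X).
\]
On the generators, with $a,b\in N$ and $\delta\in N\cap\cE$, it is given by
\begin{equation}\label{eq:mu}
\mu(ab)=q(a,b),\qquad\mu(c)=10,\qquad
\mu(\gamma_\delta)=\tfrac18\big(q(\delta)+10\big).
\end{equation}

\begin{proposition}\label{prop:mu}
For every $x\in A(X)$, the cycle $\mu(x)\Delta_Y$ decomposes cohomologically.
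\end{proposition}

\begin{proof}
By Theorem~\ref{thm:algebraic}, we can write $x=\sum_sn_s\nu_{s*}[\Sigma_s]$,
with $n_s\in\bZ$ and with morphisms $\nu_s\colon\Sigma_s\to X$ from smooth
projective surfaces. For $0\le i\le2$, let
$I_{s,i}\in\CH^{3+i}(Y\times\Sigma_s)$ be the pull-back of $h^i\cdot I$. We
define
\[
Z_i=\sum_sn_s\;{}^tI_{s,2-i}\circ I_{s,i}\in\CH^6(Y\times Y),\qquad
Z=Z_0+Z_1+Z_2.
\]
A cycle representing $I_{s,i}$ has dimension $5-i$, so it does not dominate
$Y$. Hence $Z$ is represented by a cycle supported on $D\times Y$, for some
closed subset $D\subsetneq Y$.

Let $\alpha\in T^{2j}$ and $\beta\in T^{12-2j}$. The projection formula gives
\begin{equation}\label{eq:pairing}
\int_{Y\times Y}[Z_i]\cdot(\alpha\otimes\beta)
=\int_Xx\cdot I_*(h^i\alpha)\cdot I_*(h^{2-i}\beta).
\end{equation}
The degrees of the last two factors are even and add up to $4$. A morphism of
Hodge structures from a graded piece of $T^*$ to a Tate structure is zero, so a
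factor of degree $0$ vanishes. Thus \eqref{eq:pairing} is zero unless both
factors have degree $2$, that is, unless $i=4-j$. In this case, write
$\alpha=h^{2-i}\alpha_0$ and $\beta=h^i\beta_0$ with $\alpha_0,\beta_0\in T^4$.
By \eqref{eq:isometry}, the integral equals
\[
\mu(x)\,q\big(\varphi(\alpha_0),\varphi(\beta_0)\big)
=-\mu(x)\int_Y\alpha\beta.
\]

It follows that the class $R=\mu(x)[\Delta_Y]+[Z]$ is orthogonal to
$T^*\otimes T^*$. Being a Hodge class, it is also orthogonal to
$T^*\otimes\Hdg(Y)$ and to $\Hdg(Y)\otimes T^*$. Hence it lies in
$\Hdg(Y)_\bQ\otimes\Hdg(Y)_\bQ$. The class $R$ is integral, and $\Hdg(Y)$ is a
direct summand of the free group $H^*(Y,\bZ)$. Therefore
$R\in\Hdg(Y)\otimes\Hdg(Y)$. By (2), it is a $\bZ$-linear combination of
classes of products of subvarieties of $Y$. Its component in
$H^0(Y)\otimes H^{12}(Y)$ is $\mu(x)[Y\times y]$, because $Z$ does not dominate
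the first factor. The other products do not dominate the first factor either,
which gives the required decomposition.
\end{proof}

\subsection{The discriminant}

\begin{theorem}\label{thm:diagonal}
The cycle $2\Delta_Y$ decomposes cohomologically. If the period of $X$ lies on
$\cD_{2e}$ with $e$ odd, then so does $\Delta_Y$.
\end{theorem}

\begin{proof}
The integers $n$ such that $n\Delta_Y$ decomposes cohomologically form an
ideal. By Proposition~\ref{prop:mu} and \eqref{eq:mu}, it contains
$\mu(H^2-2c)=2$.

If the period lies on $\cD_{2e}$, then $N$ contains a saturated sublattice
$\bZ H\oplus\bZ a$ of discriminant $-4e$; see the proof of
\cite[Proposition~4.1]{DM}, or \cite[Section~2.2]{BS}. Write $q(H,a)=2s$ and
$q(a)=2t$, so that $e=s^2-11t$. The class $\delta=H+2a$ lies in $N\cap\cE$ and
has square $22+8s+8t$. By \eqref{eq:mu},
\[
\mu(\gamma_\delta)=4+s+t\equiv e\pmod2.
\]
If $e$ is odd, the ideal thus contains $1$.
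\end{proof}

\begin{remark}
For $e>0$, the divisor $\cD_{2e}$ is non-empty when $e$ is a square modulo $11$
\cite[Proposition~4.1]{DM}. The period map of trivectors is dominant, so all
but finitely many of these divisors contain periods of smooth Peskine sixfolds.
The sixfolds whose diagonal decomposes cohomologically are therefore Zariski
dense in the moduli space. On the other hand, for very general $\sigma$, the
group $A(X)$ is generated by $H^2$ and $\gamma_H$, on which $\mu$ takes the
values $22$ and $4$. So Proposition~\ref{prop:mu} cannot remove the factor $2$
in that case.
\end{remark}

\appendix

\section{A Brill--Noether estimate}

Let $S$ be a K3 surface with $\Pic(S)=\bZ L$, where $L$ is ample and
$L^2=2g-2$. The first lemma is a special case of the Brill--Noether theory of
Markman and Yoshioka \cite{Mar1,Yos}. We include the short argument.

\begin{lemma}\label{lem:BN}
Let $1\le n\le g+1$ and put $\chi=g+1-n$. The locus
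\[
B_n=\{[\xi]\in S^{[n]}\mid H^1(S,L\otimes\cI_\xi)\neq0\}
\]
has dimension at most $2n-\chi-1$.
\end{lemma}

\begin{proof}
Consider the stratum where $h^1(L\otimes\cI_\xi)=i\ge1$. By Serre duality,
$\Ext^1(L\otimes\cI_\xi,\cO_S)$ has dimension $i$. In the universal extension
\[
0\longrightarrow\cO_S^{\oplus i}\longrightarrow G\longrightarrow
L\otimes\cI_\xi\longrightarrow0,
\]
the connecting map $H^1(L\otimes\cI_\xi)\to H^2(\cO_S^{\oplus i})$ is an
isomorphism. Hence $H^1(G)=H^2(G)=0$ and $h^0(G)=\chi+2i$.

The torsion-free sheaf $G$ is slope stable. Otherwise it has a slope stable
torsion-free quotient $G'$ of rank at most $i$, whose slope is at most that of
$G$. As $\Pic(S)=\bZ L$, the slope of $G'$ is non-positive. Then
$\Hom(L\otimes\cI_\xi,G')=0$, so $G'$ has a non-zero section, and stability
forces $G'\simeq\cO_S$. This contradicts $\Hom(G,\cO_S)=H^2(G)^\vee=0$.

The Mukai vector of $G$ has square $2n-2-2i\chi-2i^2$, so $G$ varies in a
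moduli space of dimension $2n-2i\chi-2i^2$ \cite{Muk}. The subscheme $\xi$ is
determined by $G$ and an $i$-dimensional subspace of $H^0(G)$, and these
subspaces depend on $i(\chi+i)$ parameters. The stratum therefore has dimension
at most $2n-i(\chi+i)\le2n-\chi-1$.
\end{proof}

\begin{lemma}\label{lem:generalW}
Let $k\ge10$ and $m=g-1-k\ge1$. If $W\subset S$ is a general set of $m$ points,
then $H^1(S,L\otimes\cI_\xi)=0$ for every finite subscheme $\xi\supset W$ of
length at most $m+4$.
\end{lemma}

\begin{proof}
For $0\le j\le4$, Lemma~\ref{lem:BN} with $\chi=k+2-j$ gives
\[
\dim B_{m+j}\le2m+3j-k-3\le2m+9-k<2m.
\]
A finite scheme has only finitely many reduced subschemes. So the sets $W$
contained in a member of some $B_{m+j}$ form a family of dimension less than
$2m=\dim S^{[m]}$.
\end{proof}

\end{document}
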